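\documentclass[11pt, a4paper, oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb, mathtools}
\usepackage[margin=2.8cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Lip}{\mathrm{Lip}}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ev}{ev}
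\DeclareMathOperator{\dist}{dist}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title[Exponential mixing for Lie group extensions]{Exponential mixing for Lie group extensions of Anosov diffeomorphisms and flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A cocycle with values in a Lie group defines an extension of the underlying
dynamics, and every unitary representation of the group yields a family of
correlation functions. For smooth accessible partially hyperbolic extensions
of pinched Anosov diffeomorphisms and flows, endowed with any Gibbs measure,
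we show that these correlations decay exponentially if and only if the
representation has a spectral gap. The group is an arbitrary connected Lie
group, and the rate depends on the representation only through its gap. In
particular, the associated systems on bundles of nilmanifolds, solvmanifolds
or other quotients by cocompact lattices are exponentially mixing, whatever
their Lyapunov exponents.
\end{abstract}

\maketitle

\section{Introduction and main results}

The size of the products of a matrix cocycle above a hyperbolic system is
described by its Lyapunov exponents, and by large deviations estimates around
them. How these products are distributed inside the group is a finer
question, which contains several classical problems on rates of mixing. The
return times of a flow form a cocycle with values in $\R$. The frame flow of
a negatively curved manifold is governed by a cocycle with values in a
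compact group.

Such problems are usually handled with tools that are specific to the group.
For the group $\R$, one uses Dolgopyat's cancellation
mechanism~\cite{dolgopyat}, often with the help of a contact form. This is
the setting of the quantitative Pesin theory of Gouëzel and
Stoyanov~\cite{GS}, who deduce exponential mixing for contact Anosov flows
from large deviations for the derivative cocycle. For compact groups, one
works in each finite-dimensional representation. For noncompact groups, one
may use large deviations to show that the products go to infinity, and then
rely on the decay of matrix coefficients. None of this applies to a general
group. The Heisenberg group, for instance, has infinite-dimensional
irreducible representations, no nonzero Lyapunov exponent, and matrix
coefficients that do not decay along the center.

Our goal is to prove one statement covering all Lie groups and all unitary
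representations. The only assumption on the joint behavior of the stable and
unstable foliations is the qualitative property of accessibility.

\subsection{The main theorem}

Let $\phi^t$ be a transitive $C^\infty$ Anosov diffeomorphism ($t\in\Z$) or
flow ($t\in\R$) on a compact connected manifold $M$. Let $G$ be a connected
Lie group. A \emph{$G$-extension} of $\phi$ is a $C^\infty$ lift $\Phi^t$ of
$\phi^t$ to a principal $G$-bundle $P\to M$, commuting with the right action
of $G$. The basic example is the skew product $(x,g)\mapsto(\phi^1 x,A(x)g)$
given by a smooth cocycle $A:M\to G$. We fix a $G$-invariant Riemannian
metric on $P$, and denote by $E^v$ the bundle tangent to the fibers.

\begin{definition}
The extension is \emph{partially hyperbolic} if, for some $t>0$, one has
everywhere
\[
  \norm{D\phi^t_{|E^s}}\,\norm{(D\Phi^t_{|E^v})^{-1}}<1,\qquad
  \norm{D\phi^{-t}_{|E^u}}\,\norm{(D\Phi^{-t}_{|E^v})^{-1}}<1.
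\]
The strong stable and unstable foliations of $\phi$ then lift to foliations
$W^s$ and $W^u$ of $P$, invariant under $\Phi$ and $G$. The extension is
\emph{accessible} if any two points of $P$ are joined by a path made of
finitely many arcs in leaves of $W^s$ or $W^u$.
\end{definition}

Recall that a linear cocycle $B^t$ above $\phi^t$ is \emph{fiber bunched} if,
for some $t>0$, one has everywhere
$\norm{B^t}\norm{(B^t)^{-1}}\norm{D\phi^t_{|E^s}}<1$, as well as the same
inequality with $-t$ and $E^u$ in place of $t$ and $E^s$. A fiber bunched
matrix cocycle defines a partially hyperbolic extension. If $G$ is compact or
nilpotent, then every extension is partially hyperbolic.

We need a restriction on the rates of the base dynamics.

\begin{definition}
\label{def:pinched}
We say that $\phi$ is \emph{pinched} in either of the following situations.
\begin{enumerate}
\item The cocycles $D\phi_{|E^s}$ and $D\phi_{|E^u}$ are fiber bunched.
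\item The derivative has narrow band spectrum. More precisely, $E^s\oplus
    E^u$ is a sum of continuous invariant subbundles on which, for a suitable
    norm, $D\phi^1$ multiplies lengths by factors in
    $[e^{\chi_i-\epsilon},e^{\chi_i+\epsilon}]$. Here, $\epsilon$ is smaller
    than $\min\abs{\chi_i}/3$ and than the thresholds $\epsilon_0(\chi)>0$
    of~\cite[Section~3]{kalinin} for $E^s$ and $E^u$.
\end{enumerate}
\end{definition}

The first condition holds for all Anosov diffeomorphisms in dimension $2$, all
Anosov flows in dimension $3$, and all geodesic flows in strictly
$1/4$-pinched negative curvature. The second one holds in a $C^1$
neighborhood of every algebraic Anosov system, in any dimension. We do not
assume that there is an invariant volume or contact form, and the strong
foliations are in general only Hölder continuous.

Let $\pi$ be a unitary representation of $G$ on a separable Hilbert space
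$\cH$, with norm $\abs{\cdot}$. Write $\abs{g}$ for the distance from $g$ to
the identity, for a left-invariant Riemannian metric. The \emph{gap} of $\pi$
is
\[
  \kappa(\pi)=\inf_{\abs{a}=1}\ \sup_{\abs{g}\leq1}\ \abs{\pi(g)a-a}.
\]
It is positive if and only if $\pi$ has no almost invariant vectors. A
\emph{$\pi$-observable} is a map $u:P\to\cH$ with $u(pg)=\pi(g)^{-1}u(p)$.
The scalar product of two $\pi$-observables is a function on $M$. We write
$\norm{u}_{\Lip}$ for the sum of the supremum of $\abs{u}$ and of the
Lipschitz constant of $u$.

\begin{thm}
\label{thm:main}
Let $\phi$ be a pinched transitive $C^\infty$ Anosov diffeomorphism or flow,
and $\mu$ the Gibbs measure of a Hölder potential. Let $G$ be a connected Lie
group, and $\Phi$ an accessible partially hyperbolic $G$-extension of $\phi$.

For every $\kappa>0$, there exists $C>0$ such that, for any unitary
representation $\pi$ of $G$ with $\kappa(\pi)\geq\kappa$, any
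$\pi$-observables $u$ and $v$, and any $t\geq0$,
\begin{equation}
\label{eq:main}
  \abs*{\int_M\langle u\circ\Phi^t,v\rangle\dd\mu}
  \leq Ce^{-C^{-1}t}\norm{u}_{\Lip}\norm{v}_{\Lip}.
\end{equation}
\end{thm}

The assumption on $\pi$ is necessary. If $\kappa(\pi)=0$, take a sequence of
almost invariant unit vectors, smoothed by a fixed convolution. Using finitely
many trivializations of $P$ and a partition of unity, one turns them into
observables with bounded Lipschitz norms whose autocorrelations at any fixed
time tend to $1$.

\subsection{Applications}

Assume that $G$ acts smoothly on a compact manifold $Z$, preserving a
probability measure $m$. Then $\Phi$ induces a dynamical system on the bundle
$P\times_GZ$, preserving a measure $\mu\otimes m$.

\begin{cor}
\label{cor:bundle}
Let $\phi$, $\mu$ and $\Phi$ be as in Theorem~\ref{thm:main}. If the
representation of $G$ on the functions with zero average in $L^2(Z,m)$ has a
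positive gap, then the induced system on $(P\times_GZ,\mu\otimes m)$ is
exponentially mixing for Hölder functions.
\end{cor}

The gap is positive when $Z=G/\Lambda$ for a cocompact lattice $\Lambda$,
since convolution operators are then compact. Thus, the corollary applies to
all bundles of compact nilmanifolds coming from accessible nilpotent
extensions. It also applies to solvable groups such as $\R\ltimes\R^2$, when
the logarithm of the expansion in the fibers behaves like a centered random
walk. This should be compared with the generalized $T,T^{-1}$ transformations
without drift, where the cocycle takes its values in an abelian subgroup, and
where correlations decay polynomially~\cite{DDKN}. Finally, when $\phi$ is a
diffeomorphism and $\mu\otimes m$ is smooth, the systems of the corollary are
Bernoulli, by~\cite{DKRH}.

\subsection{Earlier results and strategy}

Exponential mixing of Anosov flows was proved by Dolgopyat~\cite{dolgopyat}
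when the strong foliations are $C^1$ and not jointly integrable, and by
Liverani~\cite{liverani} for the volume of a contact flow. Gibbs measures of
contact flows are studied in~\cite{stoyanov,GS}. Tsujii and
Zhang~\cite{TZ} treat all smooth mixing Anosov flows in dimension $3$. For
compact groups, accessibility was related to rapid mixing by
Dolgopyat~\cite{dolgopyat_compact}, see also~\cite{PZ,CL}.
Siddiqi~\cite{siddiqi} obtains exponential mixing of locally accessible
isometric extensions when the strong foliations of the base are $C^1$. In a
recent preprint, Wu~\cite{wu} proves exponential mixing for ergodic frame flows
and for contact Anosov flows, with all Gibbs measures. For noncompact groups
acting in an exponentially mixing way, exponential mixing follows from a
nonzero drift and large deviations~\cite{DDKN}.

The main novelty of Theorem~\ref{thm:main} is that the group and the
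representation are arbitrary. It does not contain the results
of~\cite{liverani,wu}, which require no pinching. We expect that pinching can
be removed from Theorem~\ref{thm:main}, but we have not been able to do so. It
is used only through Lemma~\ref{lem:normal}.

The difficulty with a general group is that the frequency of a vector is not
preserved by the dynamics, so that there is no scale at which to run
Dolgopyat's argument. We prove instead that averaging along stable leaves a
function which is constant along unstable leaves makes it Hölder in the
direction of the group (Theorem~\ref{thm:smoothing}). This is a statement
about the holonomy around small quadrilaterals with stable and unstable
sides. In Section~\ref{sec:finite}, we approximate this holonomy to any order
by functions in finite-dimensional spaces. In Section~\ref{sec:access}, we
deduce from accessibility a polynomial lower bound on its size. In
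Section~\ref{sec:cancel}, we obtain cancellations for characters, then for all
representations of nilpotent groups, and finally for all groups by lifting the
holonomy to a free nilpotent group. Section~\ref{sec:decay} concludes the
proof.

Several ingredients have antecedents. The spaces of Section~\ref{sec:finite}
are related to the templates of~\cite{tsujii,TZ}. Approximations of finite
rank and polynomial lower bounds for the holonomy also appear in~\cite{wu}.
Proposition~\ref{prop:scalar} is a variant of the argument of Dyatlov and
Jin~\cite{DJ}. Tensor products are used to reduce nilpotent problems to abelian
ones in~\cite{GT,BG,CWS}. The lifting to a free nilpotent group is an idea of
Rothschild and Stein~\cite{RS}, which we combine with Calderón's transference
argument.

\section{Preliminaries}

The letters $C$ and $c$ denote large and small positive constants. They never
depend on the representation, except through a lower bound for its gap when
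this is specified.

\subsection{Quadrilaterals}

The leaves of $W^s$ and $W^u$ are $C^\infty$. The local leaves vary
continuously in the $C^\infty$ topology, and Hölder continuously in the $C^0$
topology~\cite{HPS,PSW}. By interpolation, their jets of any given order are
Hölder continuous. All such estimates are uniform on compact subsets of $P$.

We treat maps and flows together. For a diffeomorphism, let $\Gamma=G$ and
$F=\Phi^1$. For a flow, let $\Gamma=G\times\R$ act on $P$ by
$p\cdot(g,t)=\Phi^t(p)g$, and let $F$ be the identity. In both cases, the
orbits of $\Gamma$ are complementary to $E^s\oplus E^u$. We denote by $\fg$ the
Lie algebra of $\Gamma$, by $d$ its dimension, and by $B(r)$ the ball of radius
$r$ in $\fg$. We write $E^{cu}$ for the sum of $E^u$ and of the tangent space
to the orbits.

For $x\in W^u(p)$ and $y\in W^s(p)$ close to $p$, let $\Delta_p(x,y)$ be the
unique element of $\Gamma$ close to the identity such that
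$W^s_\loc(x)\Delta_p(x,y)$ meets $W^u_\loc(y)$. It is trivial if $x=p$ or
$y=p$, it is invariant under $F$, and
$\Delta_{p\gamma}(x\gamma,y\gamma)=\gamma^{-1}\Delta_p(x,y)\gamma$. Cutting a
quadrilateral in two gives
\begin{equation}
\label{eq:cut}
\begin{aligned}
  \Delta_p(x,y)&=\Delta_q(x,y')\,\Delta_p(q,y)&&\text{if }q\in W^u_\loc(p),\\
  \Delta_p(x,y)&=\Delta_p(x,q)\,\Delta_q(x',y)&&\text{if }q\in W^s_\loc(p).
\end{aligned}
\end{equation}
Here, $y'$ is the point of $W^s_\loc(q)$ with $y'\Delta_p(q,y)\in W^u_\loc(y)$,
and $x'$ is the intersection of $W^u_\loc(q)$ with $W^s_\loc(x)\Delta_p(x,q)$.

\subsection{Coding}

A Markov partition~\cite{bowen,ratner} codes $\phi$ by a transitive subshift
of finite type $(\Sigma,\sigma)$. For flows, there is moreover a positive
Hölder roof function $r$, depending only on the future $(z_i)_{i\geq0}$. The
measure $\mu$ corresponds to a Gibbs measure $\nu$ on $\Sigma$. Lift one
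unstable plaque of each Markov rectangle to a leaf of $W^u$, and extend this
lift along $W^s$. This gives a Hölder map $p:\Sigma\to P$, sending points with
the same future to the same stable leaf, such that
\[
  F(p(z))=p(\sigma z)\alpha(z).
\]
The cocycle $\alpha:\Sigma\to\Gamma$ is Hölder and depends only on the future.
For flows, its second component is $-r$.

For $m\geq0$, let
\[
  X_m(z)=\{x : x_i=z_i\text{ for }i\leq m\},\qquad
  Y_m(z)=\{y : y_i=z_i\text{ for }i\geq-m\}.
\]
Denote by $[x,y]$ the point with the future of $x$ and the past of $y$. This
identifies $X_m(z)\times Y_m(z)$ with the cylinder
$R_m(z)=[z_{-m},\dotsc,z_m]$. The normalized restriction of $\nu$ to $R_m(z)$
has a Hölder density of the form $1+O(e^{-cm})$ with respect to the product of
its marginals $\nu_X$ and $\nu_Y$, and this density is bounded away from $0$.
For these marginals, specifying one more symbol reduces the measure of a
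cylinder by at most a bounded factor.

For $x\in X_0(z)$, define $h(z,x)\in\Gamma$ by $p(x)h(z,x)\in W^u_\loc(p(z))$.
This is a Hölder function. It satisfies $h(z,x')=h(x,x')h(z,x)$, and
\begin{equation}
\label{eq:equiv}
  h(\sigma z,\sigma x)=\alpha(x)h(z,x)\alpha(z)^{-1}\quad\text{for }x\in X_1(z).
\end{equation}
We identify $x\in X_0(z)$ with $p(x)h(z,x)\in W^u(p(z))$, and $y\in Y_0(z)$
with $p(y)\in W^s(p(z))$. Writing $\Delta_z=\Delta_{p(z)}$, we have
\begin{equation}
\label{eq:Delta}
  \Delta_z(x,y)=h(z,x)^{-1}h(y,[x,y]).
\end{equation}

We will also use discs. Let $z^*$ have the same past $(z_i)_{i\leq0}$ as $z$,
and a reference future depending only on $z_0$. Let $D^u(z)$ be the ball of a
fixed small radius around $p(z^*)$ in its unstable leaf, for an adapted metric
lifted from $M$. We identify it with a disc in $W^u(p(z))$ through the
translation by $h(z,z^*)$. Recoding by long blocks, we can assume that the
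Markov rectangles are much smaller than these discs. Then a map of the form
$q\mapsto F^{-1}(q)\gamma_z$, with $\gamma_z$ bounded, induces a uniform
contraction $\psi_z:D^u(\sigma z)\to D^u(z)$ extending $\sigma^{-1}$. Let
$D^u_m(z)$ be the image of $D^u(\sigma^mz)$ in $D^u(z)$. It has diameter
$O(e^{-cm})$. It contains $X_m(z)$, as well as a ball of radius $ce^{-Cm}$
around $z$. Stable discs $D^s(z)$ and $D^s_m(z)$ are defined symmetrically.

\subsection{Normal forms}

We consider vector bundles above $P$ on which $F$ and $\Gamma$ act. The
bundles and the actions are $C^\infty$ along unstable leaves, and vary
continuously with the leaf in the $C^\infty$ topology. Such a bundle is
\emph{flat} if it has an invariant flat connection along unstable leaves, with
the same regularity. It is \emph{triangular} if it has a filtration by
invariant subbundles of this kind with flat quotients. Duals, tensor products
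and symmetric powers of triangular bundles are triangular.

\begin{lem}
\label{lem:normal}
If $\phi$ is pinched, then the following holds, as well as the symmetric
statement for stable leaves.
\begin{enumerate}
\item For any $j$, each unstable leaf carries a finite-dimensional space
    $\cO_j$ of smooth functions, containing all the polynomials of degree at
    most $j$ in suitable charts. The spaces and the charts vary continuously
    in the $C^\infty$ topology, and the family $\cO_j$ is invariant under $F$
    and $\Gamma$.
\item The bundles $E^{cu}$ and $TP/E^{cu}$ are triangular.
\end{enumerate}
\end{lem}
\begin{proof}
We use the theory of nonstationary normal forms, due to Guysinsky--Katok,
Sadovskaya and Kalinin--Sadovskaya, as stated in~\cite[Theorems~2.1
and~4.6]{kalinin}. It provides a continuous family of $C^\infty$ charts on the
unstable leaves of $\phi$ with the following property. In the first case of
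Definition~\ref{def:pinched}, all the maps $\phi^t$ and all the changes of
charts are affine. In the second case, they are compositions of translations
and sub-resonance polynomials: giving the weight $\chi_i$ to the coordinates of
the $i$-th band, each component has weighted degree at most its own weight.
Hence, the polynomials of (weighted) degree at most a large enough constant
satisfy~(1).

The bundle tangent to the orbits is flat, as it is trivialized by the vector
fields generating the action. It remains to consider $E^u$ and
$TP/E^{cu}\simeq E^s$. In the first case, they are fiber bunched. In the
second case, they are filtered by the sums of the bands with the largest
exponents. These sums are smooth along unstable leaves by the $C^r$ section
theorem~\cite{HPS}, and the quotients are fiber bunched. Finally, a fiber
bunched cocycle is flat. Indeed, it has invariant unstable
holonomies~\cite{KS}, and the limit defining them converges in every $C^k$
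along the leaves, since all the derivatives of $\phi^{-t}$ along unstable
leaves decay at the rate of contraction.
\end{proof}

\section{Finite-dimensional approximation of the holonomy}
\label{sec:finite}

The function $\Delta_z$ is only Hölder continuous. The following statement
will allow us to treat it as a polynomial. We write $\osc_Av$ for the
oscillation of $v$ on $A$.

\begin{prop}
\label{prop:finite}
Let $K>0$. There exist finite-dimensional spaces $V^u(z)$ and $V^s(z)$ of real
functions on $D^u(z)$ and $D^s(z)$, and constants $C,c>0$ depending on $K$,
with the following properties.
\begin{enumerate}
\item For all $z$ and $m$, there exists $Q\in V^u(z)\otimes V^s(z)\otimes\fg$,
    vanishing when $x=z$ or $y=z$, such that $\abs{\log\Delta_z-Q}\leq Ce^{-Km}$
    on $D^u_m(z)\times D^s_m(z)$.
\item For all $v\in V^u(z)$, $x\in X_0(z)$ and $n,j\geq0$, one has
    $\osc_{D^u_n(x)}v\leq C\osc_{X_n(x)}v$ and
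\begin{equation}
\label{eq:doubling}
  ce^{-Cj}\osc_{X_n(x)}v\leq\osc_{X_{n+j}(x)}v\leq Ce^{-cj}\osc_{X_n(x)}v.
\end{equation}
The symmetric inequalities hold in $V^s(z)$.
\end{enumerate}
\end{prop}

The elements of $V^u(z)$ will be polynomials in the jets of the stable leaves.
Fix integers $\ell$ and $\ell'$. A chart $(y,w)$ centered at $q\in P$ is
\emph{adapted} if $\{y=0\}$ is tangent to $E^{cu}(q)$. Consider a submanifold
through $q$ whose tangent space is complementary to $E^{cu}(q)$. Its
$\ell$-jet is a graph $w=w_1(y)+\dotsb+w_\ell(y)$, where $w_j$ is homogeneous
of degree $j$. Give the weight $2j-1$ to the coefficients of $w_j$. Let $\cJ(q)$
be the space of polynomials in these coefficients with weighted degree at most
$\ell'$.

\begin{lem}
The space $\cJ(q)$ does not depend on the adapted chart, and $\cJ$ is a
triangular bundle.
\end{lem}
\begin{proof}
Let $(y,w)\mapsto(y',w')$ be a change of adapted charts. Then $y'$ has no term
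which is linear in $w$. Along a graph, the linear part of $y\mapsto y'$ is
therefore independent of the graph. Inverting this map, we see that $w'_j$ is
the sum of the image of $w_j$ under the derivative of the change of charts and
of a polynomial in $w_1,\dotsc,w_{j-1}$. Moreover, the conjugate of the change
of charts by $(y,w)\mapsto(t^2y,tw)$ has a limit when $t\to0$. This rescaling
multiplies $w_j$ by $t^{2j-1}$, so $w'_j$ has weighted degree at most $2j-1$.
This proves the first claim.

Adapted charts can be chosen smoothly along unstable leaves, as $E^{cu}$ is
smooth along them. Order the monomials lexicographically by their degrees in
$w_\ell,\dotsc,w_1$. This defines an invariant filtration of $\cJ$. Its
quotients are obtained from $E^{cu}$ and $TP/E^{cu}$ by taking duals, tensor
products and symmetric powers. They are triangular by Lemma~\ref{lem:normal}.
\end{proof}

Given a triangular bundle, let $\cT$ be the pull-back by $\psi_z$. It maps
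sections above $D^u(z)$ to sections above $D^u(\sigma z)$.

\begin{lem}
\label{lem:lift}
Consider a triangular bundle $\cJ$, and $K>0$. For all large $k$, there exists
a continuous family of finite-dimensional spaces $\cC(z)$ of $C^k$ sections of
$\cJ$ above $D^u(z)$, depending only on the past of $z$, such that
$\cT\cC(z)=\cC(\sigma z)$ and, for any section $s$,
\begin{equation}
\label{eq:quotient}
  \dist_{C^k}(\cT^ns,\cC(\sigma^nz))\leq Ce^{-Kn}\norm{s}_{C^k}.
\end{equation}
\end{lem}
\begin{proof}
Assume first that $\cJ$ is flat. In parallel frames, $\cT$ is the composition
with $\psi_z$ followed by a bounded constant matrix. Let $\cC(z)$ be the space
of sections with coefficients in $\cO_j$. Subtracting from $s$ an element of
$\cC(z)$, we may assume that its $j$-jet vanishes at a point of $D^u_n(z)$.
All the derivatives of the map $D^u(\sigma^nz)\to D^u_n(z)$ are $O(e^{-cn})$,
where $c$ does not depend on their order. For $k>j$, it follows that
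$\norm{\cT^ns}_{C^k}\leq C_ke^{(C-cj)n}\norm{s}_{C^k}$. It suffices to take $j$
large. Note that $\cC$ consists of smooth sections, and is independent of $k$.

In general, we argue by induction on the length of the filtration. Let
$\cJ'\subseteq\cJ$ have a flat quotient $\cJ''$. Take $\cC''$ as above for
$\cJ''$. By compactness, $\norm{\cT^{-n}}\leq C_ke^{K''n}$ on $\cC''$, for some
$K''$ independent of $k$. Take $\cC'$ for $\cJ'$, with an exponent
$K'>\max(K,K'')$. Choose a splitting $\iota:\cJ''\to\cJ$ which is smooth along
leaves. For $s\in\cC''(z)$, the difference of two consecutive terms of the
sequence $\cT^n\iota\cT^{-n}s$ is
\[
  \cT^n(\cT\iota-\iota\cT)\cT^{-n-1}s.
\]
This is a section of $\cJ'$, within $Ce^{(K''-K')n}\norm{s}$ of $\cC'(z)$.
Hence, the sequence converges uniformly modulo $\cC'(z)$. Its limit is a
continuous and invariant lift of $\cC''$ modulo $\cC'$. Let $\cC$ be the space
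spanned by this lift and by $\cC'$. The space of sections of $\cJ$ modulo
$\cC$ is an extension of the corresponding quotients for $\cJ''$ and $\cJ'$. On
these, $\cT^n$ has norms $O(e^{-Kn})$ and $O(e^{-K'n})$, which
implies~\eqref{eq:quotient}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
For a section $s$ of $\cJ$, let $\ev(s)(q)$ be the value of the polynomial
$s(q)$ on the jet of $W^s(q)$ at $q$. This is a Hölder function of $q$, and
$\ev(\cT s)=\ev(s)\circ\psi_z$. Let $V^u(z)$ be the span of $\ev(\cC(z))$ and of
the constants. Define $V^s(z)$ symmetrically.

Let us prove~(1). Let $\delta=O(e^{-cm})$ bound the diameters of $D^u_m(z)$ and
$D^s_m(z)$. In the definition of $\Delta_z(x,y)$, replace $W^s(x)$ and $W^u(y)$
by their Taylor polynomials of order $\ell$ at $x$ and $y$. The intersection is
transverse and takes place within $O(\delta)$ of $p(z)$, so the error is
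$O(\delta^{\ell+1})$. By the implicit function theorem, the result is a
uniformly smooth function of $x$, $y$ and of the two jets. These variables are
within $O(\delta^c)$ of their values at $z$. If $\ell$ and then $\ell'$ are
large enough, a Taylor expansion therefore expresses $\log\Delta_z$, up to
$O(e^{-Km})$, as a bounded linear combination of boundedly many products
$\ev(s)(x)\ev(s')(y)$. Here, $s$ and $s'$ are uniformly smooth sections above
$D^u(z)$ and $D^s(z)$. By~\eqref{eq:quotient}, each factor is within
$O(e^{-Km})$ of an element of $V^u(z)$ on $D^u_m(z)$, or of $V^s(z)$ on
$D^s_m(z)$. This gives a function $Q$. We replace it with
$Q(x,y)-Q(x,z)-Q(z,y)+Q(z,z)$ to ensure that it vanishes on the two axes.

Let us prove~(2). The dimension of $V^u(z)$ is a lower semicontinuous function
of the past of $z$. Moreover, the map $v\mapsto v\circ\psi_z$ from $V^u(z)$ to
$V^u(\sigma z)$ is onto. The set of pasts for which the dimension is minimal is
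thus closed, and stable under the addition of any admissible symbol. By
transitivity, it contains all pasts. Hence, the spaces $V^u(z)$ form a
continuous bundle, on which a Hölder norm and the supremum norm are uniformly
equivalent, and $v\mapsto v\circ\psi_z$ is an isomorphism.

In particular, an element of $V^u(z)$ which is constant on some $D^u_n(x)$ is
constant. The same holds if it is constant on $X_0(z)$: this set has nonempty
interior in the leaf, so it contains such a disc. By compactness, the
oscillations of $v$ on $D^u(z)$, on $D^u_1(z)$ and on $X_0(z)$ are uniformly
comparable, and they control its Hölder constant. This proves~(2) for $n=0$.
The general case follows by applying it in $V^u(\sigma^nx)$.
\end{proof}

\section{A quantitative form of accessibility}
\label{sec:access}

A \emph{rectangle with corner $p$} is a product $A\times A'$ of two small sets
$A\subseteq W^u(p)$ and $A'\subseteq W^s(p)$ containing $p$. Its \emph{hull} is
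the closed symmetric convex hull in $\fg$ of the vectors $\log\Delta_p(x,y)$,
for $(x,y)\in A\times A'$, and of all their iterated brackets. We denote by
$\cL(z,m)$ the hull of $X_m(z)\times Y_m(z)$.

\begin{prop}
\label{prop:access}
There exists $C_0>0$ such that $\cL(z,m)\supseteq B(e^{-C_0m})$ for all $z$ and
all large enough $m$.
\end{prop}

In a rectangle of size $\delta$, the brackets of length $j$ have norm at most
$(C\delta)^j$. Suppose that we move the corner along one side, transporting the
other side as in~\eqref{eq:cut}. By the Campbell--Hausdorff formula, the old
hull $\cL$ and the new hull $\cL'$ satisfy, for every $K$,
\begin{equation}
\label{eq:corner}
  \cL'\subseteq C_K\cL+B(C_K\delta^K),
\end{equation}
and conversely. Let $s_i(\cL)$ be the largest radius of a centered
$i$-dimensional ball contained in $\cL$. By John's theorem, $\cL$ lies within
$Cs_{i+1}(\cL)$ of an $i$-dimensional subspace, and
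$s_i(\cL+B(\epsilon))\leq C(s_i(\cL)+\epsilon)$.

\begin{proof}[Proof of Proposition~\ref{prop:access}]
We show by induction on $i\leq d$ that there exists $C$ with
$s_i(\cL(z,m))\geq e^{-Cm}$ for all $z$ and all large $m$. There is nothing to
prove for $i=0$. Assume the result for some $i<d$. Let $\cL_p(r)$ be the hull
of the rectangle whose sides are the balls of radius $r$ around $p$. For some
$C_i$, we have then
\begin{equation}
\label{eq:induction}
  s_i(\cL_p(r))\geq r^{C_i}
\end{equation}
for small $r$, uniformly when $p$ is in a compact set.

\medskip
\emph{Step 1: there exists $C$ such that, for every small $r$, some $z$
satisfies $s_{i+1}(\cL_{p(z)}(r))\geq r^C$.}

Assume the contrary. Along some sequence of values of $r$ tending to $0$, the
quantity $s_{i+1}(\cL_p(r))$ is then \emph{negligible}, meaning that it is
$O(r^K)$ for every $K$. This holds uniformly on $p(\Sigma)$. Replacing $r$ with
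$r^2$ and using the action of $\Gamma$, we may assume that it holds uniformly on
each compact subset of $P$.

Choose an $i$-dimensional subspace $\fh_r(p)$ such that $\cL_p(r)$ lies within
a negligible distance of it. By~\eqref{eq:induction}, it is a subalgebra up to
a negligible error. Let $q$ be on the stable or unstable leaf of $p$, at
distance at most $r^2$. By~\eqref{eq:corner}, the set $\cL_q(r^2)$ is within a
negligible distance of both $\fh_r(p)$ and $\fh_r(q)$. As it contains an
$i$-dimensional ball of radius $r^{2C_i}$, the distance between these two
subspaces is negligible. The same is true for the endpoints of any fixed path
made of stable and unstable arcs, since such a path can be cut into $O(r^{-2})$
steps.

By accessibility, along a subsequence, $\fh_r(p)$ converges to a subalgebra
$\fh$ which does not depend on $p$. It is an ideal, as
$\cL_{p\gamma}(r^2)\subseteq\Ad(\gamma^{-1})\cL_p(r)$ for small $r$. Let $H$ be
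the corresponding connected normal subgroup of $\Gamma$.

We claim that $\Delta_p(x,y)\in H$ for every small quadrilateral. The
foliations being Hölder, we can cut it into a grid of $O(r^{-C})$
quadrilaterals of size at most $r$, whose corners are joined to $p$ by two arcs.
By~\eqref{eq:cut}, $\Delta_p(x,y)$ is a product of $O(r^{-C})$ elements whose
logarithms are within a negligible distance of $\fh_r(p)$. The partial products
stay close to the identity, as each of them is the product of the holonomies of
at most two quadrilaterals. Each multiplication creates a negligible error,
which is afterwards conjugated by a bounded element. Hence, $\log\Delta_p(x,y)$
is within a negligible distance of $\fh_r(p)$. Letting $r$ tend to $0$ proves
the claim.

Let $S(p)=\bigcup_{x\in W^u_\loc(p)}W^s_\loc(x)$. The map
$(q,\gamma)\mapsto q\gamma$, defined on $S(p)\times\Gamma$, gives continuous
local coordinates on $P$. In these coordinates, $\gamma$ is constant along
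stable plaques, and $\gamma H$ is constant along unstable plaques by the claim.
The products of $S(p)$ with the local cosets of $H$ are therefore the local
classes of the relation generated by stable moves, unstable moves and the action
of $H$. They define a topological foliation of $P$ of codimension $d-i>0$, whose
leaves are saturated by $W^s$ and $W^u$. A leaf is a countable union of
plaques, so it is not all of $P$. This contradicts accessibility.

\medskip
\emph{Step 2: the lower bound for $s_{i+1}$ holds at every point.}

Fix $z$ and a large $n$, and let $m\geq3n$. By Step~1, there exists $z'$ such
that the hull of $D^u_m(z')\times D^s_m(z')$ satisfies $s_{i+1}\geq e^{-C'm}$,
where $C'$ is independent of $m$. By transitivity, there exists
$z''\in X_m(z')$ in which the word $z_{-n}\dotsm z_n$ appears between the
positions $m$ and $m+3n$. We replace our rectangle successively with
\[
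  X_m(z')\times Y_m(z'),\qquad X_m(z'')\times Y_m(z''),\qquad
  X_{m+3n}(z'')\times Y_m(z'').
\]
The second replacement is a change of corner, controlled by~\eqref{eq:corner}.
For the other two, we use Proposition~\ref{prop:finite} with $K=C'+3$. For any
linear form $\xi$, the supremum of $\abs{\xi\circ Q}$ on the larger rectangle is
at most $e^{C_Kn}$ times its supremum on the smaller one, since $Q$ vanishes on
the axes. The symmetric convex hulls of the values of $Q$ are thus comparable
up to this factor. Moreover, only brackets of bounded length matter up to an
error $e^{-Km}$. Increasing $C_K$, we get for the hull $\cL''$ of the last
rectangle
\[
  e^{-C'm}\leq e^{C_Kn}\bigl(s_{i+1}(\cL'')+e^{-Km}\bigr).
\]
Take for $m$ a fixed multiple of $n$ with $m\geq C_Kn$. Then
$s_{i+1}(\cL'')\geq e^{-(C'+2)m}$.

An iterate $\sigma^l$ with $l\leq2m$ sends the last rectangle into $R_n(z)$. It
acts on the hull through the adjoint action of an element at distance $O(m)$
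from the identity, which costs a factor $e^{-Cm}$. Finally, we move the corner
from $\sigma^lz''$ to $z$ inside $R_n(z)$, using~\eqref{eq:corner} twice with a
large enough exponent. We obtain $s_{i+1}(\cL(z,n))\geq e^{-Cn}$, as desired.
\end{proof}

\section{Cancellations in unitary representations}
\label{sec:cancel}

Let $(X,\nu_X)$ and $(Y,\nu_Y)$ be probability spaces, $\Theta$ a map from
$X\times Y$ to a group, and $\rho$ a unitary representation of this group on
$\cH$. We study the contraction $T_\rho:L^2(Y,\cH)\to L^2(X,\cH)$ given by
\[
  T_\rho b(x)=\int\rho(\Theta(x,y))\,b(y)\dd\nu_Y(y).
\]
The notation $\norm{\cdot}$ stands for $L^2$ norms and operator norms.

\subsection{Characters}

Let $X=X_m(z)$ and $Y=Y_m(z)$, and let $f\in V^u(z)\otimes V^s(z)$. For
cylinders $I\subseteq X$ and $J\subseteq Y$, let $\omega(I,J)$ be the supremum
of
\begin{equation}
\label{eq:four}
  \abs{f(x,y)-f(x',y)-f(x,y')+f(x',y')}
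\end{equation}
over $x,x'\in I$ and $y,y'\in J$. By~\eqref{eq:doubling}, adding $j$ symbols to
$I$ or to $J$ multiplies $\omega(I,J)$ by a factor in $[ce^{-Cj},Ce^{-cj}]$.

\begin{prop}
\label{prop:scalar}
The operator $T$ with kernel $e^{if}$ satisfies
$\norm{T}\leq C\omega(X,Y)^{-c}$, where $C$ and $c$ do not depend on $z$, $m$
or $f$.
\end{prop}
\begin{proof}
Fix a small $\tau>0$. Let $I_n(x)=X_{m+n}(x)$. Partition $Y$ into the maximal
cylinders $J$ with $\omega(I_n(x),J)\leq\tau$. On $L^2(X\times Y)$, let $\cE_n$
be the averaging in $y$ over the elements of this partition, which gets coarser
when $n$ increases. Define $\cE'_n$ in the same way, with $\tau$ replaced by
$1$. Let $\cA_n$ be the orthogonal projection on the functions $g$ such that
$e^{-if}g$ depends only on $I_n(x)$ and $y$.

We need two estimates. First, for $j\leq n$,
\begin{equation}
\label{eq:commute}
  \norm{\cE_j\cA_n-\cA_n\cE_j}\leq C\tau e^{-c(n-j)}.
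\end{equation}
Indeed, both operators act separately on the sets $I_n\times J$, where $J$
belongs to the partition defining $\cE_j$. On such a set,
$f(x,y)=f_1(x)+f_2(y)+O(\tau e^{-c(n-j)})$. Without the error term, $\cA_n$
would act only in $x$ and $\cE_j$ only in $y$, so they would commute.

Second, if $\omega(I_n(x),Y)>1$ for all $x$, then
\begin{equation}
\label{eq:loss}
  \norm{\cE'_n\cA_n}\leq1-c_0,
\end{equation}
where $c_0>0$ does not depend on $\tau$. Indeed, by maximality, the cylinders
$J$ defining $\cE'_n$ satisfy $c\leq\omega(I_n,J)\leq1$. On $I_n\times J$, the
norm of $\cE'_n\cA_n$ is that of the operator $T'$ with kernel $e^{if}$, for
the normalized measures. We have $\norm{T'}^4\leq\operatorname{tr}((T'^*T')^2)$,
and this trace is the average of the cosine of~\eqref{eq:four}. The
quantity~\eqref{eq:four} belongs to $[c/2,1]$ on a product of four cylinders
obtained by adding a bounded number of symbols to $I_n$ and $J$. This
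gives~\eqref{eq:loss}.

Let $g(x,y)=e^{if(x,y)}b(y)$ with $\norm{b}=1$. Write $e_n=\norm{\cE_ng}$ and
$e_{-1}=1$, so that $\norm{Tb}\leq e_n$. We have $\cA_ng=g$ and
$\cE_ng=\cE_n\dotsm\cE_0g$. Commuting $\cA_n$ with each factor, we get
from~\eqref{eq:commute}
\[
  \norm{(1-\cA_n)\cE_ng}\leq C\tau\sum_{j=0}^ne^{-c(n-j)}e_{j-1}.
\]
For some $k=k(\tau)$, the inequality $\omega(I_n,J)\leq1$ implies
$\omega(I_{n+k},J)\leq\tau$. Thus $\cE_{n+k}=\cE_{n+k}\cE'_n\cE_n$, and
\[
  e_{n+k}\leq(1-c_0)e_n+C\tau\sum_{j=0}^ne^{-c(n-j)}e_{j-1}.
\]
Choose $\tau$ so that the sum of the coefficients is at most $1-c_0/2$. By
induction, $e_n$ decays exponentially as long as~\eqref{eq:loss} applies. This
is the case for $n\leq c\log\omega(X,Y)-C$.
\end{proof}

\subsection{Nilpotent groups}

The next lemma does not involve any dynamics.

\begin{lem}
\label{lem:nil}
Let $N$ be a connected and simply connected nilpotent Lie group, and $A\geq1$.
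Assume that $\Theta:X\times Y\to N$ has the following properties.
\begin{enumerate}
\item It takes its values in the ball of radius $A$ around the identity.
\item For all $\epsilon\in(0,1)$, there are partitions of $X$ and $Y$ into at
    most $A\epsilon^{-A}$ sets such that $\Theta$ varies by at most $\epsilon$
    on each product of two such sets.
\item For every nontrivial character $\chi=e^{i\xi\circ\log}$ of $N$, one has
    $\norm{T_\chi}\leq A\abs{\xi}^{-1/A}$.
\end{enumerate}
Then there exist $C,c>0$, depending only on $N$ and $A$, such that
$\norm{(\rho(n)-1)T_\rho}\leq C\abs{n}^c$ for every unitary representation
$\rho$ of $N$ and every $n\in N$.
\end{lem}
\begin{proof}
We may assume $\abs{n}\leq1$. If $N$ is abelian, it suffices to consider
characters, for which the norm is at most
$C\min(1,\abs{\xi}\abs{n})\abs{\xi}^{-1/A}\leq C\abs{n}^{1/A}$.

Otherwise, we argue by induction on the dimension. There are $X_1,X_2$ in the
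Lie algebra such that $X_3=[X_1,X_2]$ is nonzero and central. The lemma holds
for the quotient $N'=N/\exp(\R X_3)$. Decomposing $\rho$ as a direct integral,
we may assume that $\rho(\exp(tX_3))=e^{i\lambda t}$ for some $\lambda\in\R$. We
will prove
\begin{equation}
\label{eq:two}
  \norm{T_\rho}\leq C\abs{\lambda}^{-c},\qquad
  \norm{(\rho(n)-1)T_\rho}\leq C(1+\abs{\lambda})\abs{n}^c.
\end{equation}
The result follows, by using the first bound if
$\abs{\lambda}\geq\abs{n}^{-c/2}$ and the second one otherwise.

For the first bound, we may assume $\abs{\lambda}\geq1$. Take unit vectors
$a\in L^2(X,\cH)$ and $b\in L^2(Y,\cH)$. Let
$\tilde a(x)=a(x)\otimes\overline{a(x)}/\abs{a(x)}$, and define $\tilde b$
similarly. These are unit vectors for the representation
$\tilde\rho=\rho\otimes\bar\rho$, which factors through $N'$. By the
Cauchy--Schwarz inequality,
\[
  \abs{\langle T_\rho b,a\rangle}^2
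  \leq\iint\frac{\abs{\langle\rho(\Theta(x,y))b(y),a(x)\rangle}^2}{\abs{a(x)}\,\abs{b(y)}}
  \dd\nu_X\dd\nu_Y
  =\langle T_{\tilde\rho}\tilde b,\tilde a\rangle.
\]
Let $S$ be the average of $\tilde\rho(e^{sX_1}e^{tX_2})$ over
$\abs{s},\abs{t}\leq\epsilon$. By the induction assumption,
$\norm{(S-1)T_{\tilde\rho}}\leq C\epsilon^c$. On the other hand, the
orthogonality relations for the Heisenberg group generated by $X_1$ and $X_2$
give, for $v,v'\in\cH$,
\[
  \int_{\R^2}\abs{\langle\rho(e^{sX_1}e^{tX_2})v,v'\rangle}^2\dd s\dd t
  \leq2\pi\abs{\lambda}^{-1}\abs{v}^2\abs{v'}^2.
\]
Expanding the square, we deduce
$\norm{S^*\tilde a}^2\leq C\epsilon^{-2}\abs{\lambda}^{-1}$. Therefore,
$\abs{\langle T_\rho b,a\rangle}^2\leq
C\epsilon^c+C\epsilon^{-1}\abs{\lambda}^{-1/2}$. It suffices to take
$\epsilon=\abs{\lambda}^{-1/4}$.

For the second bound, let $\rho'$ be the representation of $N$ induced by the
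character $e^{-i\lambda t}$ of $\exp(\R X_3)$. Multiplying this character by a
fixed bump function on $N'$, we obtain a unit vector $v$ whose orbit map is
$C(1+\abs{\lambda})$-Lipschitz. The representation $\rho\otimes\rho'$ factors
through $N'$. Consider a product $I\times J$ as in~(2), and a value
$\Theta_{IJ}$ of $\Theta$ on it. For $x\in I$,
\[
  T_{\rho\otimes\rho'}(1_Jb\otimes v)(x)
  =T_\rho(1_Jb)(x)\otimes\rho'(\Theta_{IJ})v
  +O\Bigl((1+\abs{\lambda})\epsilon\int_J\abs{b}\Bigr).
\]
The operator $\rho'(n)$ moves the unit vector $\rho'(\Theta_{IJ})v$ by
$O((1+\abs{\lambda})\abs{n})$. For $\norm{b}=1$, the induction assumption thus
yields
\[
  \norm{1_I(\rho(n)-1)T_\rho(1_Jb)}
  \leq C\abs{n}^c+C(1+\abs{\lambda})(\epsilon+\abs{n})\,\nu_X(I)^{1/2}\int_J\abs{b}.
\]
Summing over $J$, and then in the $\ell^2$ sense over $I$, we get
\[
  \norm{(\rho(n)-1)T_\rho b}\leq C\epsilon^{-2A}\abs{n}^c
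  +C(1+\abs{\lambda})(\epsilon+\abs{n}).
\]
The choice $\epsilon=\abs{n}^{c/(4A)}$ completes the proof of~\eqref{eq:two}.
\end{proof}

\subsection{General Lie groups}

For a representation $\rho$ of $\Gamma$ and a vector $b$, let $\nabla b$ be the
family of the vectors $d\rho(e_i)b$, where $(e_i)$ is a basis of $\fg$. Then
$\abs{\rho(\gamma)b-b}\leq C\abs{\gamma}\abs{\nabla b}$.

\begin{prop}
\label{prop:lie}
Let $X=X_m(z)$, $Y=Y_m(z)$ and $\Theta=\Delta_z$. For every unitary
representation $\rho$ of $\Gamma$ and every $\gamma$ with
$\abs{\gamma}\leq e^{-(C_0+1)m}$,
\[
  \norm{(\rho(\gamma)-1)T_\rho b}\leq Ce^{-cm}\norm{b}+Ce^{-(C_0+3)m}\norm{\nabla b}.
\]
\end{prop}
\begin{proof}
We may assume that $m$ is large. Let $Q$ be given by
Proposition~\ref{prop:finite} for $K=C_0+3$. On $X\times Y$, it is bounded by
$\delta=e^{-c_1m}$, for some $c_1>0$. Among its values there, choose a basis
$X_1,\dotsc,X_{d'}$ of their span with maximal volume, and write
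$Q=\sum f_jX_j$. Then $\abs{f_j}\leq1$, and $f=(f_j)$ takes as values all the
vectors of the canonical basis. As $f$ vanishes on the axes, the quantity
$\omega(X,Y)$ for the function $\xi\cdot f$ is at least $c\abs{\xi}$.

Fix $k$ with $c_1k/2\geq K$. Let $\fn$ be the free nilpotent Lie algebra of step
$k$ on generators $\tilde X_1,\dotsc,\tilde X_{d'}$, and $N$ the corresponding
group. The map $\tilde\Theta=\exp(\sum f_j\tilde X_j)$ satisfies the assumptions
of Lemma~\ref{lem:nil}, by~\eqref{eq:doubling} and
Proposition~\ref{prop:scalar}, with a constant $A$ independent of $z$ and $m$.

Let $\iota:\fn\to\fg$ be the linear map sending each bracket of length at most
$k$ of the $\tilde X_j$ to the same bracket of the $X_j$. Let
$\Psi=\exp\circ\,\iota\circ\log$, so that
$\Psi(\tilde\Theta)=\Delta_z+O(e^{-Km})$. The hull $\cL(z,m)$ is within
$O(e^{-Km})$ of the image under $\iota$ of a fixed ball. By
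Proposition~\ref{prop:access} and convexity, this image contains
$B(e^{-C_0m}/2)$. Hence, $\gamma=\Psi(n_0)$ for some $n_0\in N$ with
$\abs{n_0}\leq Ce^{-m}$.

Let $\Omega\subseteq N$ be the image of the exponential of the unit ball under
the automorphism that multiplies the generators by $\delta^{-1/2}$. For $n'$ in
a fixed compact set, $\Omega n'$ and $\Omega$ differ by a proportion
$O(\delta^{1/2})$ of the Haar measure $\abs{\Omega}$. If moreover $n\in\Omega$,
then $\Psi(nn')$ is within $O(\delta^{k/2})$ of $\Psi(n)\Psi(n')$. Indeed, their
Campbell--Hausdorff series have the same terms of degree at most $k$ in the
generators, and the terms of degree $j$ have total size at most
$(C\delta^{1/2})^j$.

Define an isometry $\Xi:\cH\to L^2(N,\cH)$ by
\[
  (\Xi v)(n)=\abs{\Omega}^{-1/2}\,1_\Omega(n)\,\rho(\Psi(n))v,
\]
and let $R$ be the representation of $N$ on $L^2(N,\cH)$ by right translations.
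The previous estimates show that, for bounded $n'$,
\[
  \norm{R(n')\Xi v-\Xi\rho(\Psi(n'))v}\leq C\delta^{1/4}\abs{v}+Ce^{-Km}\abs{\nabla v}.
\]
We apply this with $v=b(y)$, for $n'=\tilde\Theta(x,y)$ and for
$n'=n_0\tilde\Theta(x,y)$, and we integrate in $y$. This gives
\[
  \norm{(\rho(\gamma)-1)T_\rho b}\leq\norm{(R(n_0)-1)T_R\,\Xi b}
  +C\delta^{1/4}\norm{b}+Ce^{-Km}\norm{\nabla b},
\]
where $T_R$ is defined with $\tilde\Theta$. By Lemma~\ref{lem:nil}, the first
term is at most $Ce^{-cm}\norm{b}$.
\end{proof}

\section{Exponential decay of correlations}
\label{sec:decay}

Let $\rho$ be a unitary representation of $\Gamma$. On $L^2(\Sigma,\nu;\cH)$,
consider the unitary operator
\[
  Uw(z)=\rho(\alpha(z))^{-1}w(\sigma z),
\]
and the conditional expectation $\Pi$ with respect to the future. The twisted
transfer operator acts on the functions of the future. It is given by
$L=\Pi U^{-1}$, or explicitly by
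\[
  Lw(x)=\sum_{\sigma x'=x}J(x')\rho(\alpha(x'))w(x'),
\]
where $J$ is a positive Hölder function. It is a contraction, and
$L^n=\Pi U^{-n}$. We say that a function $W$ is \emph{$u$-invariant} if
$W(x)=\rho(h(z,x))W(z)$ whenever $x\in X_0(z)$.

\subsection{Smoothing}

Let $S_\epsilon$ be the average of $\rho$ with respect to a smooth probability
density supported in the ball of radius $\epsilon$, obtained by rescaling a
fixed bump function. The operators $(\rho(\gamma)-1)S_\epsilon$ and
$S_\epsilon(\rho(\gamma)-1)$ have norms at most $C\abs{\gamma}/\epsilon$. No gap
is needed in the next statement.

\begin{thm}
\label{thm:smoothing}
For every unitary representation of $\Gamma$, every $u$-invariant function $W$
and every small $\epsilon>0$, one has
$\norm{(1-S_\epsilon)\Pi W}\leq C\epsilon^c\norm{W}$.
\end{thm}
\begin{proof}
Assume $\norm{W}=1$. Let $\epsilon_m=c_2e^{-(C_0+1)m}$, where $c_2>0$ is small
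enough to absorb conjugations by the values of $h$. Let $W'$ be the
$u$-invariant function with $W'(z^*)=S_{e^{-m}\epsilon_m}W(z^*)$ at the reference
points. Then $\norm{W'}\leq1$ and $\norm{\nabla W'}\leq Ce^{(C_0+2)m}$. Moreover,
$\norm{S_\epsilon(W-W')}\leq Ce^{-m}$ for all
$\epsilon\in[\epsilon_{m+1},\epsilon_m]$.

Let $\Pi_m$ be the conditional expectation with respect to $(z_i)_{i\geq-m}$.
On a cylinder $R_m(z)$, let $b$ be the restriction of $W'$ to $Y_m(z)$.
By~\eqref{eq:Delta}, we have for $x\in X_m(z)$
\[
  \Pi_mW'(x)=\rho(h(z,x))\,T_\rho b(x)+O(e^{-cm}\norm{b}).
\]
By $u$-invariance, $\norm{b}^2$ and $\norm{\nabla b}^2$ are comparable to the
averages of $\abs{W'}^2$ and $\abs{\nabla W'}^2$ on $R_m(z)$. Apply
Proposition~\ref{prop:lie}, sum over the cylinders, and use $\Pi=\Pi\Pi_m$. We
get $\norm{(\rho(\gamma)-1)\Pi W'}\leq Ce^{-cm}$ for
$\abs{\gamma}\leq\epsilon_m$. Hence,
\[
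  \norm{(S_\epsilon-S_{\epsilon_{m+1}})\Pi W}\leq Ce^{-cm}
  \quad\text{for }\epsilon\in[\epsilon_{m+1},\epsilon_m].
\]
As $S_\epsilon$ tends strongly to the identity, the result follows by summation.
\end{proof}

Let $\theta<1$ be close enough to $1$ that $\alpha$, $h$, $J$ and the product
densities of $\nu$ are Lipschitz for the symbolic distance with parameter
$\theta$. Let $E_n$ be the conditional expectation with respect to
$z_0,\dotsc,z_n$. For a function $w$ of the future, define
\[
  \norm{w}_1=\norm{w}+\norm{\nabla w}+\sup_n\theta^{-n}\norm{w-E_nw},\qquad
  \cK(\tau,w)=\inf_{w'}\bigl(\norm{w-w'}+\tau\norm{w'}_1\bigr),
\]
and, for $\beta\in(0,1)$,
\[
  \norm{w}_\beta=\sup_{0<\tau\leq1}\tau^{-\beta}\cK(\tau,w).
\]
Then $\norm{w}\leq\norm{w}_\beta\leq\norm{w}_1$. The explicit formula for $L$
gives $\norm{Lw}_1\leq C\norm{w}_1$.

\begin{lem}
\label{lem:regular}
The function $U^{-n}w$ is within $C\theta^n\norm{w}_1$ of a $u$-invariant
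function with norm at most $\norm{w}$. Moreover, there exist $\beta>0$ and
$C_1\geq1$ such that
\begin{equation}
\label{eq:regular}
  \norm{w}\leq1\ \text{ and }\ \norm{w}_1\leq\theta^{-n/2}
  \quad\Longrightarrow\quad\norm{L^nw}_\beta\leq C_1.
\end{equation}
\end{lem}
\begin{proof}
In each set $X_n(z)$, choose a point $z^{(n)}$ with a reference future after
time $n$. The function $w'(z)=\rho(h(z^{(n)},z))E_nw(z)$ is within
$C\theta^n\norm{w}_1$ of $w$, as $\abs{h(z^{(n)},z)}\leq C\theta^n$.
By~\eqref{eq:equiv}, $W=U^{-n}w'$ is $u$-invariant. This proves the first claim.

The value $\Pi W(x)$ is an average of $\rho(h(y,[x,y]))W(y)$ over the reference
points $y$, with a density which is Lipschitz in $x$. Therefore,
$\norm{S_\epsilon\Pi W}_1\leq C\epsilon^{-1}\norm{W}$. With
Theorem~\ref{thm:smoothing} and $\epsilon$ of the order of $\tau^{1/2}$, we get
$\cK(\tau,\Pi W)\leq C\tau^c\norm{W}$. Under the assumptions
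of~\eqref{eq:regular}, it follows that
\[
  \cK(\tau,L^nw)\leq\min\bigl(C\tau^c+C\theta^{n/2},\ \tau e^{C_2n}\bigr)
\]
for some $C_2$. We use the first bound if $\tau\geq e^{-2C_2n}$ and the second
one otherwise. In both cases, the result is at most $C_1\tau^\beta$ for suitable
$C_1$ and $\beta$.
\end{proof}

\subsection{Contraction of the transfer operator}

\begin{thm}
\label{thm:transfer}
For every $\kappa>0$, there exists $C>0$ such that, for every unitary
representation $\rho$ of $\Gamma$ with gap at least $\kappa$, one has
$\norm{L^nw}\leq Ce^{-C^{-1}n}\norm{w}_1$.
\end{thm}
\begin{proof}
Let $u_n$ be the supremum of $\norm{L^nw}$ over all such representations and
all $w$ with $\norm{w}_\beta\leq1$. This sequence is nonincreasing and bounded
by $1$.

\medskip
\emph{Step 1: $u_n$ tends to $0$.}

Assume that $u_n>2\eta>0$ for all $n$. Approximating within $\eta$, we find for
every $t$ a representation and a function $w$ with $\norm{w}\leq2$,
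$\norm{w}_1\leq C(\eta)$ and $\norm{L^tw}\geq\eta$. By~\eqref{eq:regular},
$\norm{L^nw}_\beta\leq2C_1$ for $n\geq n_0(\eta)$. Given $q$, take $t$ very
large. As $\norm{L^nw}$ is nonincreasing, there exists $n\in[n_0,t-q]$ such that
$v_q=L^{n+q}w$ satisfies
\[
  \norm{U^{-q}L^nw-v_q}^2=\norm{L^nw}^2-\norm{v_q}^2\leq1/q.
\]
By the first claim of Lemma~\ref{lem:regular} and the bound on
$\norm{L^nw}_\beta$, there are $u$-invariant functions $W_q$ such that
$D_q=\abs{v_q-W_q}$ tends to $0$ in $L^2$. Denote by $\rho_q$ the corresponding
representations.

Since $v_q$ depends only on the future, \eqref{eq:Delta} gives for
$x\in X_0(z)$ and $y\in Y_0(z)$
\[
  \abs{\rho_q(\Delta_z(x,y))v_q(z)-v_q(z)}\leq D_q(z)+D_q(x)+D_q(y)+D_q([x,y]).
\]
Moreover, $\abs{v_q(x)}$ and $\abs{v_q(z)}$ differ by at most $D_q(x)+D_q(z)$.
Finally, the function $\sum_j2^{\beta j/2}\abs{v_q-S_{2^{-j}}v_q}$ is bounded in
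$L^2$. Consider a cylinder $R_0$ on which the average of $\abs{v_q}^2$ is at
least $\eta^2$. By Fubini's theorem and Markov's inequality, it contains a point
$z_q$ such that $a_q=v_q(z_q)$ satisfies $c\leq\abs{a_q}\leq C$ and
\[
  \abs{\rho_q(\gamma)a_q-a_q}\leq C\abs{\gamma}^{c}\ \text{ for all }\gamma,
  \qquad
  \iint\abs{\rho_q(\Delta_{z_q}(x,y))a_q-a_q}^2\dd\nu_X\dd\nu_Y\to0.
\]
We may assume that $z_q$ converges to a point $z$. Consider the set of $\gamma$
such that $\abs{\rho_q(\gamma)a_q-a_q}\to0$. By equicontinuity, it is a closed
subgroup of $\Gamma$, and it contains all the $\Delta_z(x,y)$ since the measures
have full support. Its Lie algebra contains $\cL(z,m)$ for large $m$. By
Proposition~\ref{prop:access}, this subgroup is $\Gamma$. By equicontinuity
again, the convergence is uniform on the unit ball of $\Gamma$. This contradicts
the lower bound on the gaps.

\medskip
\emph{Step 2: $u_n$ tends to $0$ exponentially fast.}

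Let $\epsilon=1/(12C_1)$, and choose $t_0$ with $u_{t_0}\leq\epsilon$. Let
$\norm{w}_\beta\leq1$, and $v=L^{t_0}w$. Then $\norm{v}\leq\epsilon$ and
$\norm{v}_\beta\leq C$. For each $j\geq0$, approximate $v$ within
$\epsilon2^{-j}$ by a function whose norm $\norm{\cdot}_1$ is at most
$C2^{j/\beta}$. Taking differences, we get $v=\sum_{j\geq0}w_j$ with
$\norm{w_j}\leq3\epsilon2^{-j}$ and $\norm{w_j}_1\leq C2^{j/\beta}$.
By~\eqref{eq:regular}, there exists an integer $l$ such that
\[
  \norm{L^{l(j+1)}w_j}_\beta\leq3C_1\epsilon2^{-j}=2^{-j-2}\quad\text{for all }j.
\]
With the convention $u_n=1$ for $n<0$, we obtain for $n\geq t_0$
\[
  u_n\leq\sum_{j\geq0}2^{-j-2}\,u_{n-t_0-l(j+1)}.
\]
The coefficients decay exponentially and add up to $1/2$. Hence, $u_n$ decays
exponentially, by induction on $n$.
\end{proof}

\subsection{Proofs of the main results}

Let $w$ and $w'$ be functions on the two-sided shift, whose Hölder norms (for a
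fixed exponent) and whose norms $\norm{\nabla\cdot}$ are at most $1$.
Conditioning on $z_{-k},\dotsc,z_k$ changes them by $O(e^{-ck})$. Applying $U^k$
then gives functions of the future, with norms $\norm{\cdot}_1$ at most
$Ce^{Ck}$. Taking for $k$ a small multiple of $n$, we deduce from
Theorem~\ref{thm:transfer} that
\begin{equation}
\label{eq:twosided}
  \abs{\langle U^nw,w'\rangle}\leq Ce^{-cn},
\end{equation}
uniformly over the representations with gap at least $\kappa$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume $\norm{u}_{\Lip},\norm{v}_{\Lip}\leq1$. For a diffeomorphism, the
integral in~\eqref{eq:main} is $\langle U^t(u\circ p),v\circ p\rangle$ for
$\rho=\pi$. The result follows from~\eqref{eq:twosided}.

Consider now a flow. Up to a normalizing constant, the integral is the sum over
$n\geq0$ of
\[
  I_n(t)=\int_\Sigma\int_0^{r(z)}
  \bigl\langle u(\Phi^{s+t}p(z)),v(\Phi^sp(z))\bigr\rangle\,
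  1_{\{r_n(z)\leq s+t<r_{n+1}(z)\}}\dd s\dd\nu(z),
\]
where $r_n$ is the $n$-th Birkhoff sum of $r$. The function $I_n$ is continuous
and compactly supported on $\R$, and $I_n(t)=0$ if $n+1<t/\max r$. For
$\lambda\in\R$, let
\[
  u_\lambda(z)=\int_0^{r(z)}e^{-i\lambda s}u(\Phi^sp(z))\dd s,
\]
and define $v_\lambda$ similarly. A change of variables gives
\[
  \int_\R e^{-i\lambda t}I_n(t)\dd t=\langle U^nu_\lambda,v_\lambda\rangle,
\]
where $U$ is associated with the representation
$\rho(g,t)=e^{-i\lambda t}\pi(g)$ of $\Gamma$. Its gap is at least $\kappa$, for
every $\lambda$.

An integration by parts shows that $\abs{u_\lambda}\leq C(1+\abs{\lambda})^{-1}$.
It follows that $\nabla u_\lambda$ is bounded uniformly in $\lambda$. So is the
Hölder norm of $u_\lambda$, and the same holds for $v_\lambda$.
With~\eqref{eq:twosided}, we get
\[
  \abs{\langle U^nu_\lambda,v_\lambda\rangle}
  \leq C\min\bigl((1+\abs{\lambda})^{-2},e^{-cn}\bigr).
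\]
By Fourier inversion, $\abs{I_n(t)}\leq Ce^{-cn/2}$. Summing over
$n\geq t/\max r-1$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bundle}]
By approximation, it suffices to consider Lipschitz functions. Such a function
is the sum of a Lipschitz function on $M$ and of a function with zero average on
each fiber. This decomposition is orthogonal and invariant. The second component
is a Lipschitz observable for the representation of $G$ on the functions with
zero average, so Theorem~\ref{thm:main} applies to it.

It remains to check that $(\phi,\mu)$ is exponentially mixing. This is classical
for diffeomorphisms~\cite{bowen}. For flows, apply Theorem~\ref{thm:transfer} to
the characters $(g,t)\mapsto e^{i\lambda t}$. Their gap is positive for
$\lambda\neq0$, and bounded from below for $\abs{\lambda}\geq1$. Denote by $L_s$
the transfer operator with weight $Je^{-sr}$. We find that $L_{i\lambda}$ has no
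eigenvalue of modulus $1$ on Hölder functions if $\lambda\neq0$, and that
\[
  \norm{L_{i\lambda}^nw}\leq C\abs{\lambda}e^{-cn}
  \quad\text{for }\abs{\lambda}\geq1,
\]
whenever $w$ has Hölder norm at most $1$. The function $s\mapsto L_s^nw$ is
holomorphic, with norm at most $e^{Cn}$ for $\abs{\operatorname{Re}s}\leq1$. By
the two constants theorem, the above estimate extends, with a smaller $c$, to a
strip of fixed width around $\{i\lambda:\abs{\lambda}\geq2\}$. This is
Dolgopyat's estimate, from which exponential mixing of the flow follows by the
Laplace transform argument of~\cite{dolgopyat}.
\end{proof}

\end{document}
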